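\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Bisecting convex bodies in the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Take a convex body in the round $3$-sphere and cut it into two pieces of
equal volume, using a surface with as little area as possible. Among all
bodies of a given volume, which one needs the largest cut? We show the
following; see Theorem \ref{t:main} below:

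\vskip2mm
\noindent\hfil\parbox{0.9\textwidth}{Every convex body in $\Sp^3$ can be
bisected with at most the area of the equatorial disk of the geodesic ball
that has the same volume. Unless the body is itself a ball, strictly less
area suffices.}

\vskip2mm \noindent
This is the problem of the ``longest shortest fence'' for the $3$-sphere.
P\'olya, \cite{Po}, posed it for convex sets in the plane, where it was
solved more than fifty years later by Esposito, Ferone, Kawohl, Nitsch and
Trombetti, \cite{EFKNT}. It is the $L^1$ form of the problem of maximizing
the first nonzero Neumann eigenvalue; see Corollary \ref{c:cheeger}. For
domains in a hemisphere, the $L^2$ form is a theorem of Ashbaugh and
Benguria, \cite{AB}. We know of no earlier sharp result for the $L^1$ form
on the sphere.

We prove the stronger statement that a smooth strictly convex body can be
swept out by disks that all satisfy the bound. To do this, let the boundary
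move by mean curvature and let $T$ be the time at which it disappears. If
$W$ is the min-max width of the body and $r$ is the radius of the ball with
the same volume, then
\begin{equation} \label{e:intro}
  W \leq 2\pi \, (1-e^{-2T}) \leq 2\pi \, (1-\cos r) \, .
\end{equation}
The second inequality says that the volume decreases quickly, and the first
that the width decreases slowly.

Colding and Minicozzi, \cite{CM}, differentiated the width of a convex
hypersurface along the mean curvature flow and bounded the derivative from
above. We need a bound from below. For this we use the method that Marques
and Neves, \cite{MN}, developed for the Ricci flow, which combines an
optimal sweepout with an estimate for surfaces of index one. The sweepouts
come from \cite{HK} and \cite{MM}. The estimate is Proposition
\ref{p:key}, a sharp bound for the integral of the mean curvature of the
body along the edge of a free boundary minimal disk of index at most one.

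That estimate does not use convexity. As a second application, we show
that every compact domain in $\RR^3$ whose boundary has mean curvature at
least $2$ contains an embedded free boundary minimal disk of area at most
$\pi$, and we give the corresponding sharp bound in $\Sp^3$; see Theorem
\ref{t:mc}. This is a counterpart of the bound $4\pi$ in closed
$3$-manifolds with scalar curvature at least $6$; see \cite{MN},
\cite{So}. For earlier sharp bounds, which assume that every principal
curvature is at least one, see \cite{MM}.

Our arguments are three-dimensional. They do not treat cuts into unequal
volumes, nor bodies in hyperbolic space.

\section{Sweepouts by disks} \label{s:sweep}

A \emph{convex body} $K \subset \Sp^3$ is the intersection of the unit
sphere with a closed convex cone in $\RR^4$ that has nonempty interior and
is not all of $\RR^4$. It lies in a closed hemisphere. The geodesic ball
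$B_r$ has volume $\pi(2r-\sin 2r)$, and its equatorial disks have area
$2\pi(1-\cos r)$. Define $r(K) \in (0,\pi/2]$ by
$\Vol(B_{r(K)}) = \Vol(K)$, and set
\begin{equation}
  b(K) = \inf \, \{ \Per(E;K) \mid E \subset K \, , \
  \Vol(E) = \Vol(K)/2 \} \, .
\end{equation}
Here $\Per(E;K)$ is the perimeter of the measurable set $E$ in the interior
of $K$. Our main result is:

\begin{Thm} \label{t:main}
If $K \subset \Sp^3$ is a convex body and $r = r(K)$, then
\begin{equation} \label{e:main}
  b(K) \leq b(B_r) = 2\pi \, (1-\cos r) \, ,
\end{equation}
with equality only if $K$ is a geodesic ball.
\end{Thm}

The value of $b(B_r)$ is known; see Appendix \ref{a:ball}.

For a smooth domain, $N$ will denote the outward unit normal,
$\II(X,Y) = \langle \nabla_X N , Y \rangle$ the second fundamental form of
the boundary, and $H$ its trace. Thus $\partial B_r$ has $H = 2\cot r$. We
call $K$ \emph{strictly convex} if it lies in an open hemisphere and has
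smooth boundary with $\II > 0$.

\subsection{The width}

Let $K$ be strictly convex. A \emph{sweepout} of $K$ is a smooth family of
properly embedded disks $\Sigma_s \subset K$, $-1<s<1$, so that:
\begin{itemize}
\item As $s \to \pm 1$, the disks shrink to points of $\partial K$ and
their areas go to zero.
\item The volume on one (continuously chosen) side of $\Sigma_s$ goes from
$0$ to $\Vol(K)$.
\end{itemize}
The width is
\begin{equation}
  W(K) = \inf_{\{\Sigma_s\}} \, \max_s \, \Area(\Sigma_s) \, .
\end{equation}
Some slice of each sweepout bisects the volume, so
\begin{equation} \label{e:bW}
  b(K) \leq W(K) \, .
\end{equation}

A \emph{free boundary minimal disk} in a smooth domain is a smooth properly
embedded minimal disk $\Sigma$ that meets the boundary orthogonally. Let
$\nu$ be its unit normal and $A$ its second fundamental form. If the
ambient space has constant curvature $\kappa$, the second variation of area
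in the direction $\phi \, \nu$ is
\begin{equation} \label{e:Q}
  Q(\phi) = \int_{\Sigma} \left( |\nabla \phi|^2
  - (|A|^2 + 2\kappa) \, \phi^2 \right)
  - \int_{\partial \Sigma} \II(\nu,\nu) \, \phi^2 \, .
\end{equation}
The index of $\Sigma$ is the index of $Q$ on $W^{1,2}(\Sigma)$.

The min-max theory for disks is due to Gr\"uter and Jost, \cite{GJ},
\cite{Jo}. We will use two facts, which hold in every $3$-ball with
nonnegative Ricci curvature and strictly convex boundary:
\begin{itemize}
\item[(W1)] (Mazet--Mendes, \cite{MM}.) The width is the least area of a
free boundary minimal disk, and every such disk of least area has index one.
\item[(W2)] (Haslhofer--Ketover, \cite{HK}; cf.\ \cite{MM}.) There is a
sweepout in which $\Sigma_0$ is a free boundary minimal disk of area $W(K)$
and $\Area(\Sigma_s) < W(K)$ for all $s \ne 0$.
\end{itemize}

\subsection{Disks of index at most one}

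The next proposition is what controls the width along the flow. We will
assume it for now and prove it in Section \ref{s:key}.

\begin{Pro} \label{p:key}
Let $\Omega$ be a smooth compact domain in $\RR^3$ (where $\kappa = 0$) or
in $\Sp^3$ (where $\kappa = 1$). If $\Sigma \subset \Omega$ is a free
boundary minimal disk of index at most one, then the mean curvature $H$ of
$\partial \Omega$ satisfies
\begin{equation} \label{e:key}
  \int_{\partial \Sigma} H \leq 4\pi - 2\kappa \, \Area(\Sigma) \, .
\end{equation}
\end{Pro}

Equality holds for the equatorial disks of any ball. For instance, in
$B_r \subset \Sp^3$ both sides are $4\pi \cos r$.

\section{Width and volume under the flow} \label{s:flow}

Let $K \subset \Sp^3$ be strictly convex and move its boundary with
velocity $-HN$. By Huisken's theorem, \cite{Hu}, this gives a smooth
decreasing family of strictly convex bodies $K_t$, $0 \leq t < T$, that
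shrinks to a point at a finite time $T$. In this section, we prove
\eqref{e:intro}:

\begin{Thm} \label{t:width}
If $K \subset \Sp^3$ is strictly convex, then
\begin{equation}
  W(K) \leq 2\pi \, (1-e^{-2T}) \leq 2\pi \, (1 - \cos r(K)) \, .
\end{equation}
In particular, $K$ contains a free boundary minimal disk of area at most
$2\pi(1-\cos r(K))$.
\end{Thm}

\subsection{The rate of change of the width}

Set $W(t) = W(K_t)$.

\begin{Lem} \label{l:rate}
The function $W(t)$ is continuous on $[0,T)$ and goes to zero as
$t \to T$. For each $\tau \in (0,T)$,
\begin{equation} \label{e:rate}
  \limsup_{h \to 0^+} \, \frac{W(\tau - h) - W(\tau)}{h}
  \leq 4\pi - 2 \, W(\tau) \, .
\end{equation}
\end{Lem}

\begin{proof}
Fix $\tau \in [0,T)$. For $t$ near $\tau$, extend the velocity $-HN$ of
$\partial K_t$ to a smooth time-dependent vector field on $\Sp^3$, and let
$X$ be this field at time $\tau$. Integrating gives diffeomorphisms
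$\Phi_t$ with $\Phi_{\tau}$ the identity and $\Phi_t(K_{\tau}) = K_t$. They
give a bijection between the sweepouts of $K_{\tau}$ and those of $K_t$.
The Jacobian of $\Phi_t$ on a $2$-plane $P$ is
\begin{equation} \label{e:jac}
  1 + (t-\tau) \, \dv_P X + O(|t-\tau|^2) \, ,
\end{equation}
uniformly in $P$. Hence $W$ is continuous.

Central projection of an open hemisphere takes $K_t$ to a strictly convex
body in $\RR^3$. Slicing it by parallel planes gives a sweepout of $K_t$ by
totally geodesic disks. Since the diameter of $K_t$ goes to zero, so do the
areas of these disks, and thus so does $W(t)$.

Now let $\tau > 0$ and let $\{\Sigma_s\}$ be the sweepout of $K_{\tau}$
from (W2). The disk $\Sigma_0$ is minimal, its outward conormal is $N$, and
it has index one by (W1). The first variation formula and Proposition
\ref{p:key} give
\begin{equation}
  - \int_{\Sigma_0} \dv_{\Sigma_0} X
  = - \int_{\partial \Sigma_0} \langle X , N \rangle
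  = \int_{\partial \Sigma_0} H \leq 4\pi - 2 \, W(\tau) \, .
\end{equation}
Given $\epsilon > 0$, the smoothness of the sweepout and \eqref{e:jac} give
$\delta > 0$ so that, for $|s| \leq \delta$ and small $h > 0$,
\begin{equation} \label{e:near}
  \Area(\Phi_{\tau-h}(\Sigma_s)) \leq W(\tau)
  + (4\pi - 2 \, W(\tau) + \epsilon) \, h + C \, h^2 \, .
\end{equation}
For $|s| \geq \delta$, we have $\Area(\Sigma_s) \leq W(\tau) - c$ with
$c > 0$ independent of $s$. By \eqref{e:jac}, it follows that
\eqref{e:near} holds for these slices too when $h$ is small. Therefore, the
right side of \eqref{e:near} bounds $W(\tau-h)$. Let $h \to 0$ and then
$\epsilon \to 0$.
\end{proof}

\subsection{The rate of change of the volume}

For any convex body $K$, let $U(K)$ be its open $\pi/2$-neighborhood and set
\begin{equation} \label{e:M}
  M(K) = 2 \left( \Vol(U(K)) - \Vol(K) - \pi^2 \right) \, .
\end{equation}
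For a ball, this is $M(B_r) = 8\pi \sin r \cos r$. When $r(K) < \pi/2$, set
\begin{equation}
  \Theta(K) = M(K) / M(B_{r(K)}) \, .
\end{equation}
The complement of $U(K)$ is the polar set of $K$. Among convex bodies of a
given volume, balls, and only balls, have a polar set of the largest volume.
This is a form of the spherical isoperimetric inequality; see Gao, Hug and
Schneider, \cite{GHS}. Thus
\begin{equation} \label{e:theta}
  \Theta(K) \geq 1 \, , \text{ with equality only if $K$ is a ball.}
\end{equation}

\begin{Lem} \label{l:vol}
If $K$ is strictly convex, then
\begin{equation} \label{e:vol}
  \cos r(K) = \exp \left( -2 \int_0^T \Theta(K_t) \, dt \right) \, .
\end{equation}
\end{Lem}

\begin{proof}
Let $k_1 , k_2$ be the principal curvatures of $\partial K$. The normal
exponential map is a diffeomorphism from $\partial K \times (0,\pi/2)$ onto
$U(K) \setminus K$, so
\begin{align}
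  \Vol(U(K)) - \Vol(K) &= \int_{\partial K} \int_0^{\pi/2}
  (\cos s + k_1 \sin s)(\cos s + k_2 \sin s) \, ds \notag \\
  &= \frac{\pi}{4} \int_{\partial K} (1 + k_1 k_2)
  + \frac{1}{2} \int_{\partial K} H \, .
\end{align}
The first term is $\pi^2$ by Gauss--Bonnet. Hence
$M(K) = \int_{\partial K} H$, and the same holds for each $K_t$. With
$r = r(K_t)$, we get
\begin{equation}
  4\pi \sin^2 r \, \frac{dr}{dt} = \frac{d}{dt} \Vol(K_t)
  = - M(K_t) = - 8\pi \sin r \cos r \ \Theta(K_t) \, .
\end{equation}
That is, $\frac{d}{dt} \log \cos r = 2 \, \Theta(K_t)$. Integrate this and
use that $r \to 0$ as $t \to T$.
\end{proof}

\begin{proof}
(of Theorem \ref{t:width}.)
Set $y(t) = e^{-2t} \, (2\pi - W(t))$. By Lemma \ref{l:rate}, $y$ is
continuous and
\begin{equation}
  \liminf_{h \to 0^+} \, \frac{y(\tau-h) - y(\tau)}{h} \geq 0
\end{equation}
for every $\tau \in (0,T)$. A continuous function with this property is
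nonincreasing. Therefore,
\begin{equation}
  2\pi - W(K) = y(0) \geq \lim_{t \to T} y(t) = 2\pi \, e^{-2T} \, ,
\end{equation}
which is the first inequality. By \eqref{e:theta} and \eqref{e:vol}, we
have $\cos r(K) \leq e^{-2T}$, which is the second. The last claim follows
from (W1).
\end{proof}

\section{General convex bodies} \label{s:general}

It remains to remove the smoothness assumption without losing the strict
inequality.

\begin{proof}
(of Theorem \ref{t:main}.)
By Appendix \ref{a:ball}, it suffices to show that
$b(K) < 2\pi(1-\cos r)$ when $K$ is not a ball. In this case, $K$ is not a
hemisphere, so $r < \pi/2$. By \eqref{e:theta}, we can write
$\Theta(K) = 1 + 2\delta$ with $\delta > 0$.

The interior of $K$ lies in an open hemisphere, and central projection
identifies it with an open convex subset of $\RR^3$. The condition
$\II > 0$ is preserved by this projection. We can therefore exhaust the
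interior of $K$ by strictly convex bodies $K^j$, each in the interior of the
next. Let $K^j_t$ be their flows and $T_j$ the extinction times.

First, we have
\begin{equation} \label{e:lsc}
  b(K) \leq \liminf_{j \to \infty} \, b(K^j) \, .
\end{equation}
Indeed, choose $E_j \subset K^j$ with half of the volume and with
$\Per(E_j;K^j) \leq b(K^j) + 1/j$. These perimeters are bounded by
\eqref{e:bW} and Theorem \ref{t:width}. By compactness in $BV$ on each
$K^i$, and since $\Vol(K \setminus K^i) \to 0$, any subsequence of the
$E_j$ has a further subsequence that converges in $L^1$ to a set
$E \subset K$ with half of the volume. Lower semicontinuity of the
perimeter gives \eqref{e:lsc}.

Next, the sets $U(K^j)$ increase to $U(K)$. If $L \subset L' \subset K$ are
convex bodies, then $\Vol(L')$ and $\Vol(U(L'))$ lie between the
corresponding values for $L$ and for $K$. Hence there is an $i$ so that
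\begin{equation}
  \Theta(L') \geq 1 + \delta \quad \text{whenever }
  K^i \subset L' \subset K \, .
\end{equation}
Choose $\tau \in (0,T_{i+1})$ with $K^i \subset K^{i+1}_{\tau}$. By the
comparison principle for mean curvature flow, $T_j > \tau$ and
$K^i \subset K^j_t \subset K$ for all $j > i$ and $t \leq \tau$. Lemma
\ref{l:vol} and \eqref{e:theta} then give
$\cos r(K^j) \leq e^{-2T_j - 2\delta\tau}$. Combining this with
\eqref{e:bW} and Theorem \ref{t:width} yields
\begin{equation}
  b(K^j) \leq 2\pi \, (1 - e^{-2T_j})
  \leq 2\pi \left( 1 - e^{2\delta\tau} \cos r(K^j) \right) \, .
\end{equation}
Since $r(K^j) \to r$ and $\cos r > 0$, the strict inequality follows from
\eqref{e:lsc}.
\end{proof}

The Cheeger constant of $K$ is
\begin{equation}
  h(K) = \inf_{E \subset K} \,
  \frac{\Per(E;K)}{\min \{ \Vol(E) , \Vol(K \setminus E) \}} \, .
\end{equation}
By the coarea formula, it is the best constant in the Poincar\'e inequality
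$h \min_c \int_K |u-c| \leq \int_K |\nabla u|$.

\begin{Cor} \label{c:cheeger}
Among convex bodies in $\Sp^3$ of a given volume, the geodesic balls are the
only maximizers of $h$.
\end{Cor}

\begin{proof}
We always have $h(K) \leq 2 \, b(K)/\Vol(K)$. Equality holds for a convex
ball, since its isoperimetric profile is concave; see \cite{BR}. Now apply
Theorem \ref{t:main}.
\end{proof}

\section{Mean convex domains} \label{s:mc}

When there is a pointwise lower bound for $H$, Proposition \ref{p:key}
bounds the area directly, for domains of any topological type.

\begin{Thm} \label{t:mc}
Let $\Omega$ be a smooth compact connected domain.
\begin{itemize}
\item[(1)] If $\Omega \subset \RR^3$ and $H \geq 2$, then $\Omega$ contains
a free boundary minimal disk with boundary length at most $2\pi$ and area at
most $\pi$.
\item[(2)] If $\Omega \subset \Sp^3$ and $H \geq 2 \cot r$ for some
$r \in (0,\pi/2)$, then $\Omega$ contains a free boundary minimal disk with
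area at most $2\pi(1-\cos r)$.
\end{itemize}
The same bounds hold for every free boundary minimal disk of index at most
one.
\end{Thm}

These bounds are sharp, since all free boundary minimal disks in a ball are
equatorial; see \cite{Ni}, \cite{Su}.

Here and below we use Bol's inequality, \cite{Bo}, \cite{Ba}. It says that
a smooth Riemannian disk with curvature at most $\kappa$, area $a$, and
boundary length $\ell$ satisfies
\begin{equation} \label{e:bol}
  \ell^2 \geq a \, (4\pi - \kappa \, a) \, .
\end{equation}

\begin{proof}
(of Theorem \ref{t:mc}.)
We first recall why there is a disk of index at most one. Since the Ricci
curvature is nonnegative and $H > 0$, the domain is a handlebody and
contains no closed minimal surface; see \cite{La}, \cite{FL}. If its genus
is positive, then the theorem of Meeks and Yau, \cite{MY1}, \cite{MY2},
gives an embedded disk of least area among all disks whose boundary is
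homotopically nontrivial in $\partial \Omega$. This is a stable free
boundary minimal disk.

If the genus is zero, apply min-max to sweepouts by disks. In a compact
$3$-manifold with $H>0$, this gives a disjoint union of properly embedded
free boundary minimal surfaces, possibly with multiplicities. Its support
has index at most one and first Betti number at most that of the slices;
see \cite{Fr}, \cite{FS}. No component is closed, so each is a disk of
index at most one.

Now let $a$ be the area and $\ell$ the boundary length of a free boundary
minimal disk of index at most one. Its curvature is at most $\kappa$ by the
Gauss equation, so \eqref{e:bol} applies. In case (1), \eqref{e:key} gives
$\ell \leq 2\pi$ and then \eqref{e:bol} gives $a \leq \pi$. In case (2),
\eqref{e:key} gives $a < 2\pi$, so $a = 2\pi(1-\cos \rho)$ for some
$\rho \in (0,\pi/2)$. Then \eqref{e:bol} says that
$\ell \geq 2\pi \sin \rho$, and \eqref{e:key} gives
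$\cot r \, \sin \rho \leq \cos \rho$. Thus $\rho \leq r$.
\end{proof}

\section{Establishing Proposition \ref{p:key}} \label{s:key}

We will test $Q$ with the real and imaginary parts of a function that has
modulus one on $\partial \Sigma$. Transplanting such functions conformally
and balancing them by a M\"obius transformation is the method of Szeg\H{o},
\cite{Sz}, and Weinstock, \cite{We}; Bandle, \cite{Ba}, combined it with
Bol's inequality. As in \cite{PS}, the radial profile will depend on the
center. Ours is given by an explicit formula, and it requires no bound on
the total curvature of $\Sigma$ and no sign for $\II(\nu,\nu)$.

Let $g$ be the induced metric on $\Sigma$ and set
\begin{equation} \label{e:ghat}
  \hat{g} = \left( \kappa + |A|^2/2 \right) g \, .
\end{equation}
This may degenerate when $\kappa = 0$. Let $m$ be the area measure of
$\hat{g}$. The second variation becomes
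\begin{equation} \label{e:Q2}
  Q(\phi) = \int_{\Sigma} |\nabla \phi|^2 - 2 \int_{\Sigma} \phi^2 \, dm
  - \int_{\partial \Sigma} \II(\nu,\nu) \, \phi^2 \, .
\end{equation}
We need just one property of $\hat{g}$. It goes back to Barbosa and do
Carmo, \cite{BC}, and the proof is recalled in Appendix \ref{a:iso}.

\begin{Lem} \label{l:iso}
If a smooth closed disk in $\Sigma$ has $\hat{g}$-area $a$ and its boundary
has $\hat{g}$-length $\ell$, then $\ell^2 \geq a \, (4\pi - a)$.
\end{Lem}

Identify $\Sigma$ conformally, and smoothly up to the boundary, with the
closure of the unit disk $D \subset \mathbf{C}$. For $p \in D$ and
$0 < s \leq 1$, set
\begin{equation}
  \mu_p(z) = \frac{z-p}{1-\bar{p} \, z} \quad \text{and} \quad
  m_p(s) = m \left( \{ |\mu_p| < s \} \right) \, .
\end{equation}
The test functions are
\begin{equation} \label{e:up}
  u_p = \mu_p \, \exp \left( \frac{1}{2\pi} \int_{|\mu_p|}^1
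  m_p(s) \, \frac{ds}{s} \right) \, .
\end{equation}
Since $m_p(s) = O(s^2)$, each $u_p$ is Lipschitz. Moreover, $|u_p| = 1$ on
$\partial D$.

\begin{Lem} \label{l:energy}
For every $p \in D$,
\begin{equation} \label{e:energy}
  \int_{\Sigma} |\nabla u_p|^2 - 2 \int_{\Sigma} |u_p|^2 \, dm
  \leq 2\pi - m(\Sigma) \, .
\end{equation}
\end{Lem}

\begin{proof}
Use the conformal coordinates $(t,\theta)$, $t \leq 0$, given by
$\mu_p = e^{t+i\theta}$. Write $\hat{g} = \lambda^2 (dt^2 + d\theta^2)$ and
$u_p = f(t) \, e^{i\theta}$, and set
\begin{equation}
  a(t) = m_p(e^t) \quad \text{and} \quad R(t) = 1 - \frac{a(t)}{2\pi} \, .
\end{equation}
By \eqref{e:up}, we have $f' = R \, f$ and $f(0) = 1$, and $f \to 0$ as
$t \to -\infty$. The Cauchy--Schwarz inequality and Lemma \ref{l:iso} give
\begin{equation}
  a' = \int_0^{2\pi} \lambda^2 \, d\theta
  \geq \frac{1}{2\pi} \left( \int_0^{2\pi} \lambda \, d\theta \right)^2
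  \geq \frac{a \, (4\pi - a)}{2\pi} = 2\pi \, (1 - R^2) \, .
\end{equation}
Since $a' = -2\pi R'$, this is the Riccati inequality
\begin{equation} \label{e:ric}
  R' + 1 - R^2 \leq 0 \, .
\end{equation}
By conformal invariance of the Dirichlet integral, the left side of
\eqref{e:energy} is
\begin{align}
  \int_{-\infty}^0 \left( 2\pi \, ((f')^2 + f^2) - 2 f^2 a' \right) dt
  &= 2\pi \int_{-\infty}^0 f^2 \, (R^2 + 1 + 2R') \, dt \notag \\
  &= 2\pi \int_{-\infty}^0 \left( (f^2 R)' + f^2 \, (R' + 1 - R^2) \right) dt
  \, .
\end{align}
By \eqref{e:ric}, this is at most $2\pi \, R(0) = 2\pi - m(\Sigma)$.
\end{proof}

\begin{Lem} \label{l:balance}
If $\phi_1$ is a positive continuous function on $\Sigma$, then
$\int_{\Sigma} u_p \, \phi_1 = 0$ for some $p \in D$.
\end{Lem}

\begin{proof}
By Fubini's theorem, $u_p = \mu_p \, e^{\psi_p}$, where
\begin{equation}
  \psi_p(z) = \frac{1}{2\pi} \int_D
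  \log \frac{1}{\max \{ |\mu_p(z)| , |\mu_p(\zeta)| \}} \, dm(\zeta) \, .
\end{equation}
The measure $m$ is at most a constant $C$ times Lebesgue measure on $D$.
Since $-\frac{1}{2\pi} \log |\mu_p|$ is the Green's function of $D$ with
pole $p$, we get
\begin{equation} \label{e:psi}
  0 \leq \psi_p \leq \frac{C}{4} \, (1 - |p|^2) \, .
\end{equation}
In particular, the $u_p$ are uniformly bounded. For fixed $z \in D$, the
value $u_p(z)$ is continuous in $p \in D \setminus \{z\}$. By dominated
convergence, $\Psi(p) = \int_{\Sigma} u_p \, \phi_1$ is continuous on $D$.

If $p \to p_0 \in \partial D$, then $\mu_p(z) \to -p_0$ for each $z \in D$,
and $\psi_p \to 0$ by \eqref{e:psi}. Hence $\Psi$ extends continuously to
the closed disk with $\Psi(p_0) = -p_0 \int_{\Sigma} \phi_1$. This boundary
map has winding number one about the origin, so $\Psi$ has a zero in $D$.
\end{proof}

\begin{proof}
(of Proposition \ref{p:key}.)
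Let $\phi_1 > 0$ be the first eigenfunction of $Q$ with respect to the
$L^2(\Sigma)$ inner product. Since the index is at most one, $Q \geq 0$ on
the functions orthogonal to $\phi_1$. Take $p$ from Lemma \ref{l:balance}
and apply this to the real and imaginary parts of $u_p$. Adding the two
inequalities and using \eqref{e:Q2}, Lemma \ref{l:energy}, and $|u_p| = 1$
on $\partial \Sigma$ gives
\begin{equation} \label{e:nn}
  \int_{\partial \Sigma} \II(\nu,\nu) \leq 2\pi - m(\Sigma)
  = 2\pi - \kappa \, \Area(\Sigma) - \frac{1}{2} \int_{\Sigma} |A|^2 \, .
\end{equation}

Let $e$ be the unit tangent to $\partial \Sigma$. The outward conormal of
$\Sigma$ is $N$, so the geodesic curvature of $\partial \Sigma$ in $\Sigma$
is $\langle \nabla_e N , e \rangle = \II(e,e)$. The curvature of $\Sigma$
is $\kappa - |A|^2/2$. Thus Gauss--Bonnet gives
\begin{equation} \label{e:tt}
  \int_{\partial \Sigma} \II(e,e)
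  = 2\pi - \kappa \, \Area(\Sigma) + \frac{1}{2} \int_{\Sigma} |A|^2 \, .
\end{equation}
Along $\partial \Sigma$, the vectors $e$ and $\nu$ are an orthonormal frame
for $\partial \Omega$, so $H = \II(e,e) + \II(\nu,\nu)$. Adding
\eqref{e:nn} and \eqref{e:tt} gives \eqref{e:key}.
\end{proof}

\appendix

\section{Proof of Lemma \ref{l:iso}} \label{a:iso}

Set $v = |A|^2/2$. The Hopf differential of $\Sigma$ is holomorphic, so
either $v \equiv 0$ or the interior zeros of $v$ are isolated.

Suppose first that $\kappa = 1$. Then $g$ has curvature $1-v$, and
$\hat{g} = (1+v) \, g$ is a smooth metric. By \eqref{e:bol}, it suffices to
show that its curvature $\hat{K}$ is at most one. This is clear if
$v \equiv 0$. Otherwise, away from the zeros of $v$, holomorphicity of the
Hopf differential gives $\Delta \log v = 4 \, (1-v)$. Since
$x \mapsto \log(1+e^x)$ is convex,
\begin{equation}
  \Delta \log (1+v) \geq \frac{v}{1+v} \, \Delta \log v
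  = \frac{4 \, v \, (1-v)}{1+v} \, .
\end{equation}
It follows that
\begin{equation}
  \hat{K} = \frac{1 - v - \frac{1}{2} \, \Delta \log(1+v)}{1+v}
  \leq \left( \frac{1-v}{1+v} \right)^2 \leq 1 \, .
\end{equation}
By continuity, $\hat{K} \leq 1$ everywhere.

Suppose next that $\kappa = 0$. We may assume that $0 < a < 4\pi$. The
Gauss map is anti-holomorphic and nonconstant, and it pulls the round metric
on $\Sp^2$ back to $\hat{g}$. Let $n(y)$ be the number of preimages of
$y \in \Sp^2$ in the given disk, so that $\int_{\Sp^2} n = a$. Up to sign,
the image of the disk is the current with multiplicity $n$, and its boundary
is the image of the boundary curve. Hence $n$ has total variation at most
$\ell$.

Let $a_j$ be the area of $\{ n \geq j \}$, so that
$\sum_{j \geq 1} a_j = a$. The coarea formula and the isoperimetric
inequality on $\Sp^2$ give
\begin{equation}
  \ell \geq \sum_{j \geq 1} \sqrt{a_j \, (4\pi - a_j)}
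  \geq \sqrt{4\pi - a} \, \sum_{j \geq 1} \sqrt{a_j}
  \geq \sqrt{a \, (4\pi - a)} \, .
\end{equation}
This completes the proof. \qed

\section{Bisecting the ball} \label{a:ball}

We recall why $b(B_r) = 2\pi(1-\cos r)$ for $0 < r \leq \pi/2$. When
$r = \pi/2$, this follows by reflection from the isoperimetric inequality in
$\Sp^3$.

When $r < \pi/2$, the infimum is attained by a set whose relative boundary
is a smooth surface of constant mean curvature meeting $\partial B_r$
orthogonally; see \cite{Gr}. The form \eqref{e:Q} is nonnegative on
functions with mean zero. It is negative on every nonzero locally constant
function, so the surface is connected. By a theorem of Wang and Xia,
\cite{WX}, such a stable surface in a ball of a space form is totally
umbilic.

Stereographic projection takes $B_r$ to a Euclidean ball with the same
center. It takes the surface to an equatorial disk or to a spherical cap
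orthogonal to the boundary. Such a cap cuts off a proper subset of a half
ball, so it does not bisect the volume. The surface is therefore an
equatorial disk.

\end{document}
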